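\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{\Large\textbf{Hyperbolic three-manifolds\\ as real loci of Calabi--Yau threefolds}}
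\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a simply connected real Calabi--Yau threefold whose real locus is a connected closed hyperbolic three-manifold. This gives a negative answer to Koll\'ar's question whether a hyperbolic real locus forces a threefold to be of general type. It also provides an embedded hyperbolic special Lagrangian in a compact manifold with holonomy $\mathrm{SU}(3)$. We branch along a pair of complex conjugate divisors, and read off the geometry of the real locus from a local model at their intersection. The method yields hyperbolic real loci in every non-negative Kodaira dimension, and it realizes every double branched cover of the three-sphere in Kodaira dimension two.

\medskip\noindent
\emph{Mathematics Subject Classification:} 14P25, 14J32, 57K32, 53C38.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

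A basic problem in real algebraic geometry is to understand how the birational type of a variety restricts the topology of its real points. By the theorem of Nash and Tognoli, every closed smooth manifold is the real locus of some smooth projective variety. For uniruled threefolds, on the other hand, Koll\'ar found strong restrictions by running the minimal model program over $\RR$, see \cite{Kol}. Every orientable Seifert manifold is a real component of a uniruled threefold \cite{HM}, but by a theorem of Viterbo and Eliashberg, no hyperbolic manifold is \cite{Kha, EGH}. Koll\'ar asked whether hyperbolic manifolds are confined to the opposite end of the classification.

\begin{question}[Koll\'ar {\cite[\S 1]{Kol}}]\label{q:kollar}
Let $X$ be a smooth projective real threefold such that $X(\RR)$ is a hyperbolic manifold. Must $X$ be of general type?
\end{question}

We show that the answer is no, already in the lowest Kodaira dimension that the theorem of Viterbo and Eliashberg allows: there is a Calabi--Yau threefold with hyperbolic real locus (Theorem \ref{th:CY}). We then show that counterexamples of positive Kodaira dimension are abundant (Theorems \ref{th:kodaira} and \ref{th:sphere}).

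A related construction appears in the work of de Gaay Fortman \cite{dGF}. He glues the fixed loci of anti-holomorphic involutions along an orthogonal arrangement of divisors, gives the result a path metric, and uniformizes it by computing local models along the arrangement. One of his models describes a \emph{pair of complex conjugate nodes}, that is, a real point on two divisors which are exchanged by conjugation. At such a point the arrangement meets the real locus in codimension two, and dividing by the reflections of order $m$ in the two divisors divides the cone angle of the real locus by $m$, see \cite[\S 5.3]{dGF}.

Our construction changes the cone angle in the opposite direction. We prescribe the quotient, namely the flat torus $(\PP^1)^3(\RR)$, and extract square roots along two conjugate divisors. On the real locus this doubles the cone angle along a link, and so creates negative curvature. The Calabi--Yau condition bounds the degree of the divisors. It turns out to leave room for six circles, which can be placed so that no flat plane survives.

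\subsection{Construction of the threefolds}

A \emph{real variety} is a complex projective variety $Y$ with an anti-holomorphic involution $\sigma$, and $Y(\RR)$ is the fixed locus of $\sigma$. A line bundle $\LL$ on $Y$ has a conjugate $\ol\LL$, and a section $h$ of $\LL^2$ has a conjugate section $\bar h$ of $\ol\LL^2$, see Notation \ref{not:conj}.

\begin{definition}\label{def:admissible}
An \emph{admissible triple} $(Y,\LL,h)$ consists of a smooth connected real threefold $Y$, a globally generated line bundle $\LL$ on $Y$, and a section $h\in H^0(Y,\LL^2)$ whose restriction to $Y(\RR)$ is transverse to the zero section and has at least one zero. We call $h$ \emph{generic} if the divisors of $h$ and $\bar h$ are smooth and meet transversally.
\end{definition}

The section $h$ is not assumed to be real. Its zero set in $Y(\RR)$ has real codimension two, so it is a link. We attach two spaces to the triple:
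\begin{align}
M(h)&=\bigl\{(y,v)\ :\ y\in Y(\RR),\ v\in\LL_y,\ v^2=h(y)\bigr\},\label{eq:M}\\
X(h)&=\bigl\{(y,v,w)\ :\ y\in Y,\ (v,w)\in\LL_y\oplus\ol\LL_y,\ v^2=h(y),\ w^2=\bar h(y)\bigr\}.\label{eq:X}
\end{align}
The first is a double cover of $Y(\RR)$ branched along the link. The second is a bidouble cover $\pi\colon X(h)\to Y$ in the sense of \cite{Cat}. We give it the real structure
\begin{equation}\label{eq:sigma}
(y,v,w)\longmapsto(\sigma(y),\bar w,\bar v).
\end{equation}

\begin{proposition}\label{prop:construction}
Let $(Y,\LL,h)$ be an admissible triple. There are generic sections $h'$ arbitrarily close to $h$. If $h'$ is generic and sufficiently close to $h$, then $X=X(h')$ has the following properties.
\begin{enumerate}
\item It is a smooth connected projective real threefold.
\item Its canonical bundle is $K_X\cong\pi^*(K_Y\otimes\LL\otimes\ol\LL)$.
\item Its real locus is diffeomorphic to $M(h)$.
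\end{enumerate}
\end{proposition}

\subsection{A Calabi--Yau threefold with hyperbolic real locus}

Take $Y=(\PP^1)^3$ with its standard real structure and coordinates $x=[x_0:x_1]$, $y=[y_0:y_1]$, $z=[z_0:z_1]$. Let $\LL=\OO(1,1,1)$, and put
\begin{equation}\label{eq:h0}
g(x,y)=x_1(y_1+y_0)+i\,x_0(y_1-y_0),\qquad h_0=g(x,y)\,g(y,z)\,g(z,x).
\end{equation}
The triple $(Y,\LL,h_0)$ is admissible, and the real zeros of $h_0$ form six disjoint circles in the three-torus (Lemma \ref{lem:zeros}). Our main result is the following.

\begin{theorem}\label{th:CY}
Let $h$ be a generic form of tridegree $(2,2,2)$ sufficiently close to $h_0$, and let $X=X(h)$.
\begin{enumerate}
\item The real variety $X$ is a smooth simply connected projective threefold with trivial canonical bundle.
\item The real locus $X(\RR)$ is a connected closed orientable hyperbolic three-manifold. It is diffeomorphic to $M(h_0)$, and it fibres over the circle with fibre of genus four.
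\end{enumerate}
In particular, Question \ref{q:kollar} has a negative answer.
\end{theorem}

If we write $h=A+iB$ with $A$ and $B$ real, and $v=a+ib$, $w=a-ib$, then $X$ is given by the two real equations $a^2-b^2=A$ and $2ab=B$.

Branched covers of the three-torus are a classical source of negative curvature. Thurston obtained a fibred hyperbolic orbifold from three orthogonal circles, see \cite{Sul}. Gromov observed that branching along geodesic subspaces preserves non-positive curvature \cite{Gro}, and our way of excluding flat planes follows that of Brady \cite{Bra}. Complements of straight links in the three-torus are studied in \cite{HP}. What is new here is that a link which is complicated enough for hyperbolicity is also the real zero set of a single anticanonical form.

\subsection{Special Lagrangian submanifolds}

Real loci are a standard source of special Lagrangian submanifolds, see for instance \cite{Bry}. Theorem \ref{th:CY} therefore has the following consequence.

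\begin{corollary}\label{cor:slag}
There is a compact Ricci-flat K\"ahler threefold with holonomy $\mathrm{SU}(3)$ that contains an embedded, totally geodesic, special Lagrangian submanifold diffeomorphic to a closed hyperbolic manifold.
\end{corollary}

Real Lagrangians in Calabi--Yau threefolds have been studied by means of torus fibrations in \cite{AP}, and recently by means of K3 fibrations in \cite{CPS}. Mak and Ruddat constructed Lagrangian graph manifolds in the mirror quintic \cite{MR}. We know of no earlier hyperbolic real locus, or embedded hyperbolic special Lagrangian, in a compact Calabi--Yau threefold.

\subsection{Positive Kodaira dimension}

We write $\kappa(X)$ for the Kodaira dimension of $X$.

\begin{theorem}\label{th:kodaira}
For each $\kappa\in\{1,2,3\}$ and each integer $e\ge1$, there is a smooth projective real threefold of Kodaira dimension $\kappa$ whose real locus is a connected covering space of $M(h_0)$ of degree $e$. In particular, hyperbolic real loci of arbitrarily large volume occur in Kodaira dimension one.
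\end{theorem}

A threefold with $\kappa=-\infty$ is uniruled \cite{Miy, Mor}, and no real component of a smooth uniruled threefold admits a metric of negative sectional curvature \cite[Theorem 1.7.5]{EGH}. Together with Theorems \ref{th:CY} and \ref{th:kodaira}, this determines what hyperbolicity alone says about the Kodaira dimension.

\begin{corollary}
The Kodaira dimensions of smooth projective real threefolds with connected hyperbolic real locus are exactly $0$, $1$, $2$ and $3$. The single manifold $M(h_0)$ occurs for all four values.
\end{corollary}

In Kodaira dimension two the construction is much more flexible.

\begin{theorem}\label{th:sphere}
Let $M$ be the double cover of $S^3$ branched along a non-empty link. Then $M$ is diffeomorphic to the real locus of a smooth projective real threefold of Kodaira dimension two.
\end{theorem}

Every closed orientable three-manifold of Heegaard genus at most two is such a cover \cite{BiH}. Thus Theorem \ref{th:sphere} applies to the Weeks manifold, and to the $1/n$ surgeries on the figure-eight knot. The latter include infinitely many hyperbolic integral homology spheres of bounded volume \cite{Thu80}, and only finitely many of these are arithmetic \cite{Bor}. So Question \ref{q:kollar} fails for non-arithmetic manifolds and for homology spheres as well.

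Our methods do not decide the following questions.

\begin{question}
Is there a smooth real quintic threefold with hyperbolic real locus? Is there a closed three-manifold that occurs as a real locus only on threefolds of general type? What is the answer to Question \ref{q:kollar} in dimension at least four?
\end{question}

\section{Branching along conjugate divisors}\label{sec:cover}

In this section we prove Proposition \ref{prop:construction}.

\begin{notation}\label{not:conj}
Let $\LL$ be a line bundle on a real variety $(Y,\sigma)$. We let $\ol\LL$ be the holomorphic line bundle whose fibre at $y$ is the complex conjugate of the vector space $\LL_{\sigma(y)}$. There is a tautological anti-holomorphic bijection $\LL\to\ol\LL$ which covers $\sigma$ and is anti-linear on fibres. We denote both this map and its inverse by $v\mapsto\bar v$, and we do the same for tensor powers. For a section $h$ of $\LL^2$, we put $\bar h(y)=\ol{h(\sigma(y))}$.
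\end{notation}

Fix an admissible triple $(Y,\LL,h)$.

\subsection{The real cover}

\begin{lemma}\label{lem:stable}
The space $M(h)$ is a closed smooth three-manifold, and $M(h)\to Y(\RR)$ is a double cover branched along the zero set of $h$. If $h'$ is a smooth section of $\LL^2|_{Y(\RR)}$ that is sufficiently $C^1$-close to $h$, then $h'$ is transverse to the zero section, it has a zero, and $M(h')$ is diffeomorphic to $M(h)$.
\end{lemma}

\begin{proof}
In a local trivialization, the function $(y,v)\mapsto v^2-h(y)$ is a submersion along its zero set. Where $v\ne0$, this is seen by varying $v$. Where $v=0$, it is the transversality of $h$. Hence $M(h)$ is smooth, and it is clearly compact. Near a zero of $h$, there are coordinates $(u,s)\in\CC\times\RR$ on $Y(\RR)$ in which $h=u$. The projection then reads
\begin{equation}\label{eq:local}
(v,s)\longmapsto(v^2,s).
\end{equation}

Transversality and the existence of a transverse zero are $C^1$-open conditions. So for $h'$ close to $h$ they hold for all $h_t=(1-t)h+th'$ with $t\in[0,1]$. The manifolds $M(h_t)$ are the fibres of a proper submersion onto $[0,1]$, and Ehresmann's theorem applies.
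\end{proof}

This proof only uses the restriction of $h$ to $Y(\RR)$. The lemma therefore holds for every smooth section over $Y(\RR)$ that is transverse to the zero section and has a zero.

\subsection{The complex cover}

\begin{lemma}\label{lem:generic}
Generic sections are dense in $V=H^0(Y,\LL^2)$ for the Euclidean topology.
\end{lemma}

\begin{proof}
Let $\ol V=H^0(Y,\ol\LL^2)$. Both line bundles are globally generated. By Bertini's theorem, there is a non-empty Zariski open subset $U\subset V\oplus\ol V$ of pairs whose divisors are smooth and meet transversally. The set $\{(f,\bar f):f\in V\}$ is a real form of the complex vector space $V\oplus\ol V$. Each of its non-empty Euclidean open subsets is therefore Zariski dense in $V\oplus\ol V$, and so meets $U$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:construction}]
The first assertion is Lemma \ref{lem:generic}. Let $h'$ be generic and close enough to $h$ for Lemma \ref{lem:stable} to apply.

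1. The map $\pi\colon X\to Y$ is finite, so $X$ is projective. Near a point where $h'$ and $\bar h'$ both vanish, they are part of a system of coordinates $(u_1,u_2,u_3)$ on $Y$. There $X$ is smooth with coordinates $(v,w,u_3)$, and
\begin{equation}\label{eq:bidouble}
\pi(v,w,u_3)=(v^2,w^2,u_3).
\end{equation}
At the other points of $Y$, at least one of the two square roots is unramified, and $X$ is smooth for the same reason.

The group $(\ZZ/2)^2$ acts on $X$ by changing the signs of $v$ and $w$. It acts transitively on the set of connected components, because $Y$ is connected. Each of the two generators has a fixed point, since $h'$ and $\bar h'$ have zeros. So each generator preserves one component, and hence all of them, the group being abelian. Thus $X$ is connected. Formula \eqref{eq:sigma} defines an anti-holomorphic involution of $\LL\oplus\ol\LL$ that exchanges the two equations in \eqref{eq:X}, so it preserves $X$.

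2. The ramification divisor of $\pi$ is $\{v=0\}+\{w=0\}$, and $v$ and $w$ are sections of $\pi^*\LL$ and $\pi^*\ol\LL$. The assertion follows from the Hurwitz formula.

3. A point $(y,v,w)$ is fixed by \eqref{eq:sigma} if and only if $y\in Y(\RR)$ and $w=\bar v$. For such a point, the second equation in \eqref{eq:X} is the conjugate of the first. Hence $X(\RR)=M(h')$, which is diffeomorphic to $M(h)$ by Lemma \ref{lem:stable}.
\end{proof}

\begin{remark}
The preimage $\pi^{-1}(Y(\RR))$ satisfies $w^2=\bar v^2$. It is the union of the fixed loci $\{w=\bar v\}$ and $\{w=-\bar v\}$ of two anti-holomorphic involutions, and these meet over the link. This is the model of \cite[\S 5.3]{dGF} for one pair of complex conjugate nodes and $m=2$. The manifold $Y(\RR)$ plays the role of the glued quotient, and $X(\RR)$ that of one of the pieces.
\end{remark}

\section{Six circles in the three-torus}\label{sec:link}

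We now determine the real zeros of the form $h_0$ in \eqref{eq:h0}, and record the property of this link on which hyperbolicity depends.

\begin{notation}\label{not:lines}
Let $T=\RR^3/4\ZZ^3$, with its flat metric and coordinates $(\theta_1,\theta_2,\theta_3)$. We identify $T$ with $(\PP^1)^3(\RR)$ by applying the diffeomorphism
\[
\RR/4\ZZ\longrightarrow\PP^1(\RR),\qquad\theta\longmapsto[\cos(\pi\theta/4):\sin(\pi\theta/4)]
\]
in each factor. Let $\Pi\subset\ZZ^2$ be the set of pairs congruent to $(0,1)$ or $(2,3)$ modulo $4$. Define three families of parallel lines in $\RR^3$:
\[
\HH_1=\{(\theta_2,\theta_3)\in\Pi\},\qquad
\HH_2=\{(\theta_3,\theta_1)\in\Pi\},\qquad
\HH_3=\{(\theta_1,\theta_2)\in\Pi\}.
\]
Let $\HH=\HH_1\cup\HH_2\cup\HH_3$, and let $L\subset T$ be the image of $\HH$. Both sets are invariant under cyclic permutation of the coordinates.
\end{notation}

\begin{lemma}\label{lem:zeros}
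The set $L$ is a disjoint union of six circles, and it is the zero set of $h_0$ on $T$. The triple $((\PP^1)^3,\OO(1,1,1),h_0)$ is admissible.
\end{lemma}

\begin{proof}
Each $\HH_j$ projects to two disjoint circles. The coordinate $\theta_2$ is even on $\HH_1$ and odd on $\HH_3$, so these two families are disjoint. By cyclic symmetry, all three families are pairwise disjoint.

Put $a=\pi\theta_1/4$ and $b=\pi(\theta_2-1)/4$. In the coordinates of Notation \ref{not:lines}, we have $y_1+y_0=\sqrt2\cos b$ and $y_1-y_0=\sqrt2\sin b$. Hence
\[
g(x,y)=\sqrt2\,(\sin a\cos b+i\cos a\sin b).
\]
This vanishes exactly when $(a,b)$ is congruent to $(0,0)$ or $(\pi/2,\pi/2)$ modulo $\pi$, that is, when $(\theta_1,\theta_2)\in\Pi$. The Jacobian determinant of $(a,b)\mapsto(\sin a\cos b,\cos a\sin b)$ is
\[
\cos^2a\cos^2b-\sin^2a\sin^2b,
\]
which equals $\pm1$ at these points. So $g(x,y)$ vanishes transversally, along the image of $\HH_3$. Likewise $g(y,z)$ and $g(z,x)$ vanish transversally along the images of $\HH_1$ and $\HH_2$. The three zero sets are disjoint, so the product $h_0$ vanishes transversally along $L$.
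\end{proof}

\begin{lemma}\label{lem:cage}
The arrangement $\HH$ has the following properties.
\begin{enumerate}
\item Every affine plane in $\RR^3$ meets $\HH$.
\item Two distinct parallel lines of $\HH$ are at distance at least $2$.
\item Let $\ell$ be a line of $\HH$, and let $P$ be an open half-plane bounded by $\ell$. Then $P$ contains a point of $\HH$ at distance at most $\sqrt2$ from $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. A plane is transverse to at least one coordinate direction, and then it meets every line in that direction.

2. The difference of two elements of $\Pi$ lies in $2\ZZ^2$.

3. By symmetry we may assume that $\ell=\{(m,n)\}\times\RR$ with $m$ even and $n$ odd. Call the third coordinate direction vertical. The half-plane $P$ projects to a ray from $(m,n)$ in the $(\theta_1,\theta_2)$-plane. This ray crosses the boundary of the square $[m-1,m+1]\times[n-1,n+1]$ at a point $(c_1,c_2)$. So $P$ contains the vertical line over $(c_1,c_2)$, which is at distance at most $\sqrt2$ from $\ell$. Either $c_2$ is an even integer or $c_1$ is an odd integer. In the first case, $(c_1,c_2,c_2+1)$ lies in $\HH_1$. In the second case, $(c_1,c_2,c_1-1)$ lies in $\HH_2$.
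\end{proof}

\section{Hyperbolic structure of the real locus}\label{sec:hyperbolic}

Write $M=M(h_0)$, and let $q\colon M\to T$ be the double cover branched along $L$. This section establishes the following result.

\begin{proposition}\label{prop:hyperbolic}
The manifold $M$ is connected and orientable, it fibres over the circle with fibre a closed surface of genus four, and it admits a hyperbolic metric.
\end{proposition}

\subsection{The path metric}

The unit cubes of $\RR^3$ divide $T$ into $64$ cubes, and $L$ lies in the one-skeleton. Thus $M$ is glued from $128$ unit cubes. We give $M$ the resulting path metric, which is the pull-back of the metric of $T$ by $q$.

Let $\wt M$ be the universal cover of $M$, and let $p\colon\wt M\to\RR^3$ be a lift of $q$. We call the components of $p^{-1}(\HH)$ the \emph{singular lines}. They form a locally finite family, and $p$ maps each of them isometrically onto a line of $\HH$. Away from the singular lines, $p$ is a local isometry. By \eqref{eq:local}, \emph{every} point of $p^{-1}(\HH)$ has a neighbourhood isometric to a neighbourhood of the origin in $C\times\RR$, where $C$ is the Euclidean cone of angle $4\pi$.

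\begin{lemma}\label{lem:cat0}
The manifold $M$ is connected and orientable, and $\wt M$ is a $\mathrm{CAT}(0)$ space.
\end{lemma}

\begin{proof}
A double cover of $T$ branched along a non-empty link is connected, and it inherits an orientation from $T$.

The link of a vertex of $M$ that does not lie over $L$ is the suspension of a cycle of length four. The circles of $L$ are straight and disjoint, so the link of a vertex over $L$ is the suspension of a cycle of length eight. Both are flag simplicial complexes. By Gromov's criterion \cite[Theorem II.5.20]{BH}, the space $M$ is non-positively curved. By the Cartan--Hadamard theorem \cite[Theorem II.4.1]{BH}, its universal cover is $\mathrm{CAT}(0)$.
\end{proof}

\subsection{Absence of flat planes}

A \emph{flat} is a subspace of $\wt M$ isometric to the Euclidean plane.

\begin{lemma}\label{lem:contains}
If a flat $E\subset\wt M$ meets a singular line $\lambda$, then $\lambda\subset E$.
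\end{lemma}

\begin{proof}
Let $o\in E\cap\lambda$. The space of directions $S$ of $\wt M$ at $o$ is the double cover of the round sphere $S^2$ branched at two poles, and the poles are the directions of $\lambda$. The directions of $E$ at $o$ form a closed geodesic $\gamma$ of length $2\pi$ in $S$.

Suppose that $\gamma$ avoids the poles. Its image in $S^2$ is then a closed geodesic of length $2\pi$, hence a great circle traversed once. This circle separates the poles, so it has no closed lift to $S$. This is a contradiction. So $\gamma$ passes through a pole. A geodesic issuing from a pole is a meridian, and therefore $\gamma$ passes through the other pole as well.

A small ball around $o$ is a cone, so a geodesic from $o$ is determined inside this ball by its direction. It follows that $E$ contains a neighbourhood of $o$ in $\lambda$. Thus $E\cap\lambda$ is open in $\lambda$. It is also closed, since $E$ is complete, and the lemma follows.
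\end{proof}

\begin{lemma}\label{lem:noflats}
The space $\wt M$ contains no flat.
\end{lemma}

\begin{proof}
Suppose that $E\subset\wt M$ is a flat. Let $U\subset E$ be a connected open subset that meets no singular line. Near each point of $U$, the map $p$ is an isometry onto an open subset of $\RR^3$. Hence $p|_U$ is locally the restriction of an affine isometric embedding $E\to\RR^3$. As $U$ is connected, one such embedding serves for all of $U$. Moreover, $p(U)$ is disjoint from $\HH$.

If $E$ meets no singular line, we take $U=E$ and obtain an affine plane disjoint from $\HH$. This contradicts item 1 of Lemma \ref{lem:cage}.

So $E$ contains a singular line $\lambda$, by Lemma \ref{lem:contains}. By the same lemma, every other singular line that meets $E$ is a straight line in $E$. It is disjoint from $\lambda$, hence parallel to $\lambda$. Choose one side of $\lambda$ in $E$. Let $d\in(0,\infty]$ be the distance from $\lambda$ to the next singular line on that side, with $d=\infty$ if there is none. Let $U$ be the open strip of width $d$ along $\lambda$ on that side.

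By the first paragraph, $p(U)$ is the open strip of width $d$ along $\ell=p(\lambda)$ in some half-plane bounded by $\ell$, and it is disjoint from $\HH$. Item 3 of Lemma \ref{lem:cage} gives $d\le\sqrt2$. In particular $d$ is finite. The second boundary line of $U$ is then singular, and $p$ maps it to a line of $\HH$ parallel to $\ell$ at distance $d$. Item 2 of Lemma \ref{lem:cage} gives $d\ge2$, a contradiction.
\end{proof}

\subsection{Uniformization}

We use the hyperbolization theorem in the following form.

\begin{theorem}[Thurston \cite{Thu86}, see also \cite{Ota}]\label{th:thurston}
Let $N$ be a closed orientable three-manifold that fibres over the circle with connected fibre of genus at least two. If $\pi_1(N)$ has no subgroup isomorphic to $\ZZ^2$, then $N$ admits a hyperbolic metric.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:hyperbolic}]
Connectedness and orientability are part of Lemma \ref{lem:cat0}. Consider the map
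\[
\varphi\colon T\longrightarrow\RR/4\ZZ,\qquad\varphi(\theta_1,\theta_2,\theta_3)=\theta_1+\theta_2+\theta_3.
\]
It is a submersion whose fibres are two-tori, and it restricts to a diffeomorphism on each circle of $L$. By \eqref{eq:local}, the composition $\varphi\circ q$ is a submersion, hence a fibre bundle. Its fibres are double covers of a torus branched at six points. They are connected and have Euler characteristic $-6$, so their genus is four.

The group $\pi_1(M)$ acts properly and cocompactly by isometries on the $\mathrm{CAT}(0)$ space $\wt M$. By the flat torus theorem \cite[Theorem II.7.1]{BH}, a subgroup isomorphic to $\ZZ^2$ would preserve a flat. There is no flat, by Lemma \ref{lem:noflats}. We conclude by Theorem \ref{th:thurston}.
\end{proof}

\section{Kodaira dimension}\label{sec:kodaira}

Here we deduce Theorem \ref{th:CY}, Corollary \ref{cor:slag} and Theorem \ref{th:kodaira}. Throughout this section, $Y=(\PP^1)^3$.

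\subsection{The Calabi--Yau threefold}

\begin{lemma}\label{lem:lefschetz}
Let $Z\to Z'$ be a double cover of smooth connected projective threefolds, branched along a smooth ample divisor $B$. Then $\pi_1(Z)\cong\pi_1(Z')$.
\end{lemma}

\begin{proof}
The ramification divisor $R\subset Z$ is isomorphic to $B$. It is ample, because $2R$ is the pull-back of $B$ by a finite map. The Lefschetz hyperplane theorem gives $\pi_1(Z)\cong\pi_1(R)\cong\pi_1(B)\cong\pi_1(Z')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:CY}]
By Lemma \ref{lem:zeros}, Proposition \ref{prop:construction} applies to $(Y,\LL,h_0)$ with $\LL=\OO(1,1,1)$. So $X$ is a smooth connected projective real threefold. Since $\ol\LL\cong\LL$ and $K_Y=\OO(-2,-2,-2)$, the bundle $K_X$ is trivial.

The map $\pi$ factors as $X\to X_1\to Y$, where $X_1=\{v^2=h\}$. The second map is a double cover branched along the smooth ample divisor of $h$. The first is a double cover branched along the pull-back of the divisor of $\bar h$. This pull-back is ample, and it is smooth because the two divisors are transverse. Two applications of Lemma \ref{lem:lefschetz} show that $X$ is simply connected. This proves item 1.

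We have $X(\RR)\cong M(h_0)$ by Proposition \ref{prop:construction}, so item 2 is Proposition \ref{prop:hyperbolic}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:slag}]
This is the usual argument, cf.\ \cite{Bry}. Let $X$ be as in Theorem \ref{th:CY}, with real structure $\sigma$. The K\"ahler class $c=c_1(\pi^*\OO(1,1,1))$ satisfies $\sigma^*c=-c$. By Yau's theorem \cite{Yau}, it contains a unique Ricci-flat K\"ahler form $\omega$. The form $-\sigma^*\omega$ has the same properties, so $\sigma^*\omega=-\omega$. Thus $\sigma$ is an isometry, and $X(\RR)$ is totally geodesic and Lagrangian.

The map $\Omega\mapsto\ol{\sigma^*\Omega}$ is an anti-linear involution of the line $H^0(X,K_X)$, so it fixes some $\Omega\ne0$. The imaginary part of $\Omega$ vanishes on $X(\RR)$, which is therefore special Lagrangian. Finally, a compact simply connected Ricci-flat K\"ahler threefold has holonomy $\mathrm{SU}(3)$, by the decomposition theorem \cite{Bea}.
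\end{proof}

\subsection{Base change}

\begin{lemma}\label{lem:maps}
For each $e\ge1$ there is a real morphism $f_e\colon\PP^1\to\PP^1$ of degree at least two whose restriction to $\PP^1(\RR)$ is a smooth covering map of degree $e$.
\end{lemma}

\begin{proof}
For $e\ge2$, identify $\PP^1(\RR)$ with the unit circle by a M\"obius transformation and take the $e$-th power map. For $e=1$, take $f_1(t)=t+t/(t^2+1)$, which has degree three. Its derivative $1+(1-t^2)/(1+t^2)^2$ is positive on $\RR$, and its only real pole is a simple pole at infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:kodaira}]
Let $\Phi\colon Y\to Y$ be the product map that is $f_e$ on the first factor, $f_1$ on the next $\kappa-1$ factors, and the identity on the remaining ones. Let $d_1,d_2,d_3$ be the degrees of these three maps, so that exactly $\kappa$ of the $d_j$ exceed one. The restriction of $\Phi$ to $T$ is a smooth covering of degree $e$. Hence the triple
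\[
(Y,\OO(d_1,d_2,d_3),\Phi^*h_0)
\]
is admissible. The manifold $M(\Phi^*h_0)$ is the fibre product of $q\colon M\to T$ and $\Phi\colon T\to T$, so it is a covering space of $M$ of degree $e$. It is connected, being a double cover of $T$ branched along a non-empty link.

Proposition \ref{prop:construction} provides a threefold $X$ with this real locus and with
\[
K_X\cong\pi^*\OO(2d_1-2,\,2d_2-2,\,2d_3-2).
\]
This is the pull-back of an ample line bundle under a surjective morphism $X\to(\PP^1)^\kappa$. Therefore $\kappa(X)=\kappa$.
\end{proof}

\section{Double branched covers of the three-sphere}\label{sec:sphere}

It remains to prove Theorem \ref{th:sphere}. We write
\[
S^3=\{(z,b)\in\CC\times\RR^2:|z|^2+|b|^2=1\},
\]
and we let $\Delta\subset\RR^2$ be the open unit disc. The projection $(z,b)\mapsto b$ is the real part of a conic bundle. To keep the Kodaira dimension equal to two, we need an equation for the link that has degree at most two in $z$. Its degree in $b$ may be arbitrary.

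\subsection{Quadratic equations for links}

\begin{lemma}\label{lem:diagram}
Every non-empty link has a diagram in $\Delta$ whose regions can be labelled by $0$, $1$ and $2$ in such a way that
\begin{enumerate}
\item the labels on the two sides of an edge differ by one;
\item the labels around each crossing are $0,1,2,1$, in cyclic order;
\item the region adjacent to $\partial\Delta$ has label $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every link has a \emph{special} diagram, that is, a diagram for which the surface formed by the shaded regions of a chessboard colouring, joined by half-twisted bands at the crossings, is orientable \cite[Proposition 13.15]{BZ}. Regard the diagram as lying on $S^2$, and orient this surface. Label the unshaded regions by $1$. Label a shaded region by $0$ if its orientation agrees with that of $S^2$, and by $2$ otherwise. The two shaded regions at a crossing are joined by a half twist, so their labels are different. This gives items 1 and 2. Reversing the orientation if necessary, we may assume that some region has label $0$. We place the point at infinity in that region.
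\end{proof}

\begin{lemma}\label{lem:quadratic}
Let $J\subset S^3$ be a non-empty link. There are smooth functions $a_0,a_1,a_2\colon\ol\Delta\to\CC$ such that
\[
f(z,b)=a_2(b)z^2+a_1(b)z+a_0(b)
\]
vanishes transversally on $S^3$, along a link equivalent to $J$ or to its mirror image.
\end{lemma}

\begin{proof}
Put $r(b)=(1-|b|^2)^{1/2}$. The map $(b,\zeta)\mapsto(r(b)\zeta,b)$ identifies $\Delta\times S^1$ with the open subset $\{z\ne0\}$ of $S^3$. Take a diagram of $J$ as in Lemma \ref{lem:diagram}. Choose a smooth height function $\tau$ on its strands, with values in $(-1,1)$, which near each crossing is constant on each strand and larger on the upper one. The points $(b,e^{i\tau})$, with $b$ on a strand, form a link $J'$ inside a ball of $\Delta\times S^1$. It is equivalent to $J$ or to its mirror image.

Taking roots identifies the projective space of non-zero polynomials of degree at most two in $\zeta$ with $\Sym^2\PP^1(\CC)$. Let $D_-$ and $D_+$ be the open discs in $\PP^1(\CC)$ inside and outside the unit circle. For $k=0,1,2$, let
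\[
U_k=\Sym^kD_-\times\Sym^{2-k}D_+\subset\Sym^2\PP^1(\CC).
\]
These sets are open and contractible. We construct a smooth map $\rho\colon\ol\Delta\to\Sym^2\PP^1(\CC)$ in three steps.

\emph{Crossings.} Near a crossing, choose coordinates $(u_1,u_2)$ such that the strands are $\{u_j=0\}$ and the label of a quadrant is the number of $u_j$ that are positive on it. This is possible by item 2 of Lemma \ref{lem:diagram}. Let $\tau_1\ne\tau_2$ be the heights of the two strands, and put
\[
\rho=\{e^{-u_1+i\tau_1},\ e^{-u_2+i\tau_2}\}.
\]

\emph{Edges.} Along an edge, choose a defining function $u$ that is positive on the side with the larger label, and extend $\tau$ to a neighbourhood of the edge. We do so compatibly with the choices made at the crossings. The first root is $e^{-u+i\tau}$. The second root has already been defined near the ends of the edge. There it lies in $D_-$ if the edge separates the labels $1$ and $2$, and in $D_+$ if it separates the labels $0$ and $1$. We extend it along the edge with values in the same disc. On a closed edge without crossings we take it to be a constant in that disc.

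\emph{Regions.} The map $\rho$ is now defined near the diagram. Where it is defined, it sends each region with label $k$ into $U_k$. Near $\partial\Delta$ we put $\rho=\{\infty,\infty\}\in U_0$, which is consistent with item 3 of Lemma \ref{lem:diagram}. Since $U_k$ is contractible, after shrinking these neighbourhoods we can extend $\rho$ smoothly over each region with label $k$, with values in $U_k$.

As $\ol\Delta$ is contractible, $\rho$ lifts to a smooth family of non-zero polynomials
\[
P_b(\zeta)=c_2(b)\zeta^2+c_1(b)\zeta+c_0(b).
\]
By construction, the zero set of $P$ on $\Delta\times S^1$ is $J'$. At a point of $J'$ the root is simple, so $P$ is locally a nowhere vanishing multiple of $\zeta-e^{-u+i\tau}$. The derivatives of this function with respect to $\arg\zeta$ and $u$ are linearly independent over $\RR$. Hence $P$ vanishes transversally.

Near $\partial\Delta$ we have $c_1=c_2=0$ and $c_0\ne0$. So the functions $a_j=c_j/r^j$ are smooth on $\ol\Delta$. The resulting function $f$ agrees with $P$ on $\{z\ne0\}$ and has no zeros on $\{z=0\}$.
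\end{proof}

\subsection{Proof of Theorem \ref{th:sphere}}

\begin{proof}[Proof of Theorem \ref{th:sphere}]
Let $M$ be the double cover of $S^3$ branched along $J$, and let $f$ be as in Lemma \ref{lem:quadratic}. Then $M$ is diffeomorphic to $\{v^2=f\}\subset S^3\times\CC$. Write $b=(s,t)$. By the Weierstrass approximation theorem and Lemma \ref{lem:stable}, we may assume that the $a_j$ are complex polynomials in $s$ and $t$. Choose an integer $k\ge1$ such that their degrees are at most $2k$.

Consider the smooth quadric
\[
Q=\{zz'+s^2+t^2=x_0^2\}\subset\PP^4,
\]
with the real structure $[x_0:s:t:z:z']\mapsto[\bar x_0:\bar s:\bar t:\bar z':\bar z]$. Its real locus lies in the chart $x_0=1$ and equals $S^3$. The line $x_0=s=t=0$ meets $Q$ transversally in the two conjugate points
\[
o=[0:0:0:1:0],\qquad\bar o=[0:0:0:0:1].
\]
Let $Y$ be the blow-up of $Q$ at these two points. It is a smooth real threefold with $Y(\RR)=S^3$. Let $E$ and $\bar E$ be the exceptional divisors over $o$ and $\bar o$, and let $H$ be the pull-back of the hyperplane class. Then
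\[
K_Y=-3H+2E+2\bar E.
\]
The class $F=H-E-\bar E$ is generated by the sections $x_0,s,t$, which define a surjective real morphism $\psi\colon Y\to\PP^2$. The class $H-\bar E$ is generated by the sections $x_0,s,t,z$. Hence the line bundle
\[
\LL=\OO_Y(H-\bar E+kF)
\]
is globally generated.

Let $0\le j\le2$, and let $R$ be a form of degree $2k+2-j$ in $x_0,s,t$. Each monomial of $z^jR$ is a product of two sections of $H-\bar E$ and $2k$ sections of $F$, so $z^jR$ is a section of $\LL^2$. Thus the homogenization of $f$ in degree $2k+2$ is a section $h$ of $\LL^2$. The section $x_0^{k+1}$ trivializes $\LL$ over $Y(\RR)$, and in this trivialization $h$ restricts to $f$. So $(Y,\LL,h)$ is admissible and $M(h)\cong M$.

Proposition \ref{prop:construction} gives a smooth projective real threefold $X$ with $X(\RR)\cong M$. Its canonical class is the pull-back of
\[
K_Y+(H-\bar E+kF)+(H-E+kF)=(2k-1)F.
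\]
In other words, $K_X\cong(\psi\circ\pi)^*\OO_{\PP^2}(2k-1)$. Since $2k-1>0$ and $\psi\circ\pi$ is surjective, we obtain $\kappa(X)=2$.
\end{proof}

\end{document}
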